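\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Lc}{\mathcal L}
\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\tilt}{tilt}

\title{\textbf{Stable integral varifolds of codimension $1$ with
$p$-summable mean curvature: regularity and compactness}}
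\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bellettini and Wickramasekera proved a codimension $7$ regularity theorem for
integral varifolds of finite index whose mean curvature is prescribed by an
ambient $C^{1,\alpha}$ function. We show that such a theorem holds with no
prescribing function, no stationarity or orientation hypothesis, and no
restriction on touching sets. Let $V$ be an integral $n$-varifold in an
$(n+1)$-manifold, with generalised mean curvature in $L^p$, $p>n$, and without
classical singularities. Suppose that the second variation form has finite index
on the part of $V$ that is locally a sum of ordered $W^{2,p}$ graphs. Then the
complement of that part has dimension at most $n-7$. These varifolds also satisfy
a compactness theorem. As an application we obtain the prescribed mean curvature
theorem for Lipschitz prescribing functions, without its orientation hypothesis
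at touching singularities. The proof does not use the earlier sheeting and
minimum distance theorems.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{BW19}, Bellettini and Wickramasekera studied integral $n$-varifolds, in
a Riemannian manifold of dimension $n+1$, whose regular part has mean curvature
prescribed by a function $g\in C^{1,\alpha}$. According to their main results
\cite[Theorems 1.1 and 1.3]{BW19}, outside a set of dimension at most $n-7$ the
support of such a varifold consists locally of one or two $C^2$ discs that do not
cross. The hypotheses fall into two groups:
\begin{itemize}
\item[(i)] the generalised mean curvature is in $L^p$ for some $p>n$, there are
no classical singularities, and the Morse index is finite;
\item[(ii)] the regular part is stationary for the functional
$J_g=\text{Area}+\text{Vol}_g$, touching sets are small (condition (\textbf T)),
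and, for general $g$, two orientation conditions (b$^T$) and (b$^*$) hold.
\end{itemize}

Here we prove regularity and compactness theorems from hypotheses of the first
kind alone (Theorems \ref{thm:reg} and \ref{thm:comp}). The mean curvature is an
arbitrary $L^p$ function. The local model is a stack of ordered $W^{2,p}$ graphs,
any number of which may touch on a set of any size, and the index is measured on
the set where this model applies. Hypotheses of the second kind serve only to
pass from $W^{2,p}$ to $C^2$. For that step $g$ may be Lipschitz, and (b$^T$) is
not needed (Theorem \ref{thm:pmc}).

The theory began with Schoen and Simon \cite{SS81}, who assumed a small singular
set. Wickramasekera \cite{Wic14} replaced that assumption, for stationary
varifolds, by the absence of classical singularities, and constant mean curvature
was treated in \cite{BW18}. The results closest to ours are
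\cite[Theorem 9.1]{BW19} and its application to Allen--Cahn limits in
\cite{BW20}. That theorem is also non-variational, but it assumes that a sheeting
theorem with $C^2$ sheets is already known at lower densities. Aiex, McCurdy and
Minter \cite{AMM26} have since proved rectifiability and Minkowski bounds for the
singular set, within the class of \cite{BW19}. Wang and Zhou \cite{WZ23} studied
ordered sheets that are known beforehand to be $C^{1,\alpha}$. Work of Bellettini
and Jiang on mean curvature prescribed by an ambient Sobolev function is listed
as in preparation in \cite{BLPS26}; we have not seen it.

\subsection{Sheeted points and other definitions}

Throughout, $n\ge2$, $n<p<\infty$, $\alpha=1-n/p$, and $N$ is a smooth Riemannian
manifold of dimension $n+1$. For an integral $n$-varifold $V$ in $N$ we write
$M=\spt\|V\|$, $\Theta$ for the density and $H$ for the generalised mean
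curvature.

\begin{df}[\textit{Sheeted set}]
A point of $M$ is \emph{sheeted} if, in some chart around it,
$V=\sum_{j=1}^q|\graph u_j|$ with $u_1\le\dots\le u_q$ of class $W^{2,p}$. The
set of sheeted points is $\sh V$, and $\Sigma(V)=M\setminus\sh V$.
\end{df}

Ordered $C^1$ graphs are tangent where they meet, so $T_xV$ is continuous on
$\sh V$. Their second derivatives agree almost everywhere on coincidence sets.
Hence the second fundamental form $A$ is defined almost everywhere on $\sh V$,
and every sheet has mean curvature $H$.

\begin{df}[\textit{Classical singularities}]
A point $x$ is a \emph{classical singularity} if near $x$ we have
$V=\sum_{j=1}^m|S_j|$, where the $S_j$ are $C^{1,\eta}$
hypersurfaces-with-boundary ($\eta>0$) with a common boundary $\Gamma\ni x$, $V$
is sheeted off $\Gamma$, and the tangent half-planes of the $S_j$ at $x$ do not
lie in one hyperplane. It is \emph{strict} if any two $S_j$ either coincide or
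meet only along $\Gamma$.
\end{df}

Strict classical singularities are classical singularities in the sense of
\cite{Wic14,BW19}. For stationary varifolds every classical singularity is
strict, by the maximum principle. In general the non-strict ones have to be
excluded as well (Appendix \ref{app}).

\subsection{Regularity and compactness}

\begin{thm}[\textbf{regularity}]\label{thm:reg}
Let $V$ be an integral $n$-varifold in $N$ such that:
\begin{itemize}
\item[(a1)] $\delta V=-H\|V\|$ with $H\in L^p_{\rm loc}(\|V\|)$;
\item[(a2)] $V$ has no classical singularities;
\item[(c)] every point has a neighbourhood $U$ such that, for some
$0\le W\in L^{p/2}(\|V\|)$, the form
\begin{equation}\label{Q}
Q(\phi)=\int\big(|\nabla\phi|^2-|A|^2\phi^2+W\phi^2\big)\,d\|V\|
\end{equation}
has finite index on $C^1_c(U\setminus\Sigma(V))$.
\end{itemize}
Then $\Sigma(V)$ is empty if $n\le6$, is discrete if $n=7$, and has Hausdorff
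dimension at most $n-7$ if $n\ge8$.
\end{thm}

The Simons cone shows that the dimension bound is sharp. The class $W^{2,p}$ is
also sharp, since every $W^{2,p}$ hypersurface satisfies the hypotheses with
$W=|A|^2$.

\begin{oss}\label{rem:V'}
In (c) one may integrate against $\|V'\|$ instead of $\|V\|$. Here $V'$ is any
integral varifold in $U\setminus\Sigma(V)$ with support $U\cap\sh V$, all of
whose points are sheeted, and with $\|V'\|\le\|V\|$. We give the proof in this
generality.
\end{oss}

\begin{thm}[\textbf{compactness}]\label{thm:comp}
Let $V_k$ satisfy (a1) and (a2), and let $Q_k$ be the form \eqref{Q} for $V_k$
with a potential $W_k\ge0$. Suppose that on each open $U\subset\subset N$ the
mass, $\|H_k\|_{L^p}$, $\|W_k\|_{L^{p/2}}$ and the index of $Q_k$ are bounded
independently of $k$. Then a subsequence converges to a varifold $V$ satisfying
(a1), (a2) and (c), with $W\|V\|=\lim W_k\|V_k\|$, and the index in $U$ is lower
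semicontinuous along it. Outside $\Sigma(V)$ and a locally finite set, the
convergence is sheet by sheet, in $C^1$ and weakly in $W^{2,p}$.
\end{thm}

\subsection{Prescribed mean curvature}

We recall some terminology from \cite{BW19}. The set ${\rm reg}_1V$ consists of
the points near which $M$ is an embedded $C^1$ hypersurface. A \emph{touching
singularity} is a point outside ${\rm reg}_1V$ near which $M$ is the union of two
ordered $C^{1,\eta}$ graphs; their intersection is the \emph{coincidence set}.
The set $\text{gen-reg}\,V$ consists of the points near which $M$ is one $C^2$
graph or two ordered ones.

\begin{thm}[\textbf{Lipschitz prescribing functions}]\label{thm:pmc}
Let $g:N\to\R$ be locally Lipschitz. Let $V$ satisfy (a1), (a2) and the
following:
\begin{itemize}
\item[(\textbf T)] near each touching singularity, the coincidence set meets
$\{g\ne0\}$ in an $\Hc^n$-null set;
\item[(\textbf T$_0$)] $H=0$ almost everywhere on $\{g=0\}$;
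\item[(b)] ${\rm reg}_1V$ has, locally, mean curvature $g\nu$ for a continuous
unit normal $\nu$;
\item[(b$^*$)] in each orientable open set that meets $M$ only in
$\text{\rm gen-reg}\,V$, we have $V=\iota_\#|S|$ for a proper oriented $C^2$
immersion $\iota$ with mean curvature $g\nu$;
\item[(c$'$)] hypothesis (c) holds with $M\setminus\text{\rm gen-reg}\,V$ in
place of $\Sigma(V)$.
\end{itemize}
Then $\Sigma(V)$ obeys the bounds of Theorem \ref{thm:reg}. Near each other point
of $M$, the set $M$ is one graph or two ordered graphs, of class $C^{2,\theta}$
for all $\theta<1$. Where $g\neq0$, the coincidence set lies locally in an
$(n-1)$-dimensional $C^1$ submanifold. If $N$ is orientable, (b$^*$) applies to
$N\setminus\Sigma(V)$.

If $g$ has no zeros, then (b$^*$) may be omitted, (a2) is needed only for strict
classical singularities, and in (c$'$) one may integrate against $\Hc^n$ on $M$.
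In this case $M\setminus\Sigma(V)$ is the image of a two-sided immersion with
mean curvature $g\nu$, proper in $N\setminus\Sigma(V)$.
\end{thm}

\begin{oss}
For $g\in C^1$, the second variation of $J_g$ is at most $Q$ when $W$ is a local
bound for $|{\rm Ric}|+|Dg|$. Also, for $g>0$, weak stability gives index at most
one. So the second part of Theorem \ref{thm:pmc} contains
\cite[Theorem 1.1]{BW19}.

The first part removes (b$^T$) from \cite[Theorem 1.3]{BW19}, a possibility
raised in \cite[Appendix B]{BW19}. It adds (\textbf T$_0$), and it excludes
non-strict classical singularities. The examples in Appendix \ref{app} show that
the conclusion fails without either addition, even if $g$ is smooth and (b$^T$)
holds. Both are therefore needed in \cite[Theorem 1.3]{BW19} as well.
\end{oss}

\subsection{Remarks on the proof}

The induction on density, and the distinction between coarse and fine blow-ups,
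come from \cite{Wic14}. Measuring the decay relative to unions of half-planes,
uniformly as they flatten, follows Minter and Wickramasekera \cite{MW24}. The
linear problem for the fine blow-up goes back to Simon \cite{Sim93}. Section
\ref{sec:stab} adapts Bellettini's De Giorgi iteration \cite{Bel25} and the
slicing argument of \cite{SS81}.

The main new step is the proof of the decay. In the spirit of Simon's scaling
proof of the Schauder estimates \cite{Sim97}, we blow up at a point and scale
where a weighted excess is almost maximal. Our weight increases towards both
large and small scales. The bound at small scales replaces the non-concentration
estimates of \cite{Sim93,Wic14}, and it makes the argument insensitive to the way
in which the sheets touch.

\section{Preliminaries}

\subsection{Localization}

Embed $N$ isometrically in some $\R^\ell$, and let $\bH$ be the mean curvature of
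$V$ in $\R^\ell$. It lies in $L^p_{\rm loc}$ and is perpendicular to $T_xV$ almost
everywhere \cite[5.8]{Bra78}. Write $V_{x,r}$ for the image of $V$ under
$y\mapsto(y-x)/r$.

\begin{df}
$V$ is \emph{$\kappa$-admissible} in $B_R\subset\R^\ell$ if:
\begin{itemize}
\item the ambient manifold contains $0$ and is a graph over $T_0N$, with second
and third derivatives bounded by $\kappa$;
\item $\|\bH\|_{L^p}\le\kappa$, and $V$ has no classical singularities;
\item for some $V'$ as in Remark \ref{rem:V'} and some $W\ge0$ with
$\|W\|_{L^{p/2}}\le\kappa^2$,
\begin{equation}\label{stab}
\int|A|^2\phi^2\,d\|V'\|\le\int(|\nabla\phi|^2+W\phi^2)\,d\|V'\|
\quad\text{for all }\phi\in C^1_c(B_R\setminus\Sigma(V)).
\end{equation}
\end{itemize}
An \emph{admissible sequence} is a convergent sequence of $\kappa_k$-admissible
varifolds $V_k$ with $\kappa_k\to0$ and $T_0N_k=\R^{n+1}$.
\end{df}

If $\kappa R$ is small, $x\in M$ and $r\le1$, then $V_{x,r}$ is
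$c\kappa r^\alpha$-admissible in its domain. On bounded sets, $N$ and its tangent
spaces differ from $T_0N$ by $O(\kappa)$. This discrepancy is dominated by the
stated error in every estimate below. We therefore use the coordinates of $T_0N$
on $N$, and identify nearby tangent spaces by a rotation, without further
comment.

A varifold as in Theorem \ref{thm:reg} becomes admissible after rescaling about
any $x\in M$. Indeed, if $Q$ took negative values in every punctured ball about
$x$, it would be negative on infinitely many functions with disjoint supports. So
$Q\ge0$ in some punctured ball, and a point has zero capacity because $n\ge2$
(compare \cite[Section 2.2]{BW19}).

\subsection{Classical results}

We use freely the monotonicity formula, the constancy theorem, and Allard's
compactness and regularity theorems \cite{All72,Sim83}. In particular, the limit
of an admissible sequence is a stationary integral varifold in $\R^{n+1}$, the
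supports converge locally in Hausdorff distance, and density is upper
semicontinuous along the sequence. Constants $c$ may depend on $n,\ell,p$, on
mass bounds, and on parameters that have already been fixed.

For an affine $n$-plane $P$ put $\tilt_P(x)=|\pi_{T_xV}-\pi_P|$, where $\pi$
denotes orthogonal projection. If $M\cap B_{2s}(x)$ lies within $\delta s$ of $P$
and $s$ is bounded, then \cite[22.2]{Sim83}
\begin{equation}\label{cacc}
\int_{B_s(x)}\tilt_P^2\,d\|V\|\le c\,s^n(\delta^2+\kappa^2).
\end{equation}

Next, let $V_k\to q|P|$ be an admissible sequence in $B_8$. Let $\theta_k(y)$ be
the sum of the densities of $V_k$ at the points of $B_2$ that project to
$y\in P$. Then for large $k$
\begin{equation}\label{alm}
\int_{P\cap B_1}|\theta_k-q|\le c\int_{B_8}\big(\tilt_P^2+|\bH|^p\big)\,d\|V_k\|.
\end{equation}
This is part of Almgren's Lipschitz approximation \cite{Alm00}, in the form given
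in \cite[Lemma 5.7]{Men12}. There $\theta_k=q$ outside an exceptional set. The
measure of that set and the mass above it are bounded by a multiple of
$\|V_k\|(B)$, where $B$ consists of the centres of balls on which the mean tilt
or the scale-invariant first variation is not small. Besicovitch's theorem and
H\"older's inequality bound $\|V_k\|(B)$ by the right side of \eqref{alm}.

\subsection{Books}

A \emph{book} in $\R^{n+1}$ is a finite union $C$ of half-hyperplanes
$L+[0,\infty)e_j$, its \emph{pages}. Here the \emph{spine} $L$ is an
$(n-1)$-dimensional subspace and $e_j\in L^\perp$ are unit vectors. An
\emph{$m$-book} has at most $m$ pages. Hyperplanes are allowed. A \emph{book
cone} is a stationary integral cone supported on a book. Its density is $m/2$,
where $m$ is the number of pages counted with multiplicity.

We write points as $(z,y)\in L^\perp\times L$. With $n_j$ a unit normal to the
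$j$th page, set
\[
\|\xi\|_C=\max_j|\xi\cdot n_j|,\qquad
\eps(C)=\min\{\|\xi\|_C:\xi\in L^\perp,\ |\xi|=1\}.
\]
We call $\eps(C)$ the \emph{opening} of $C$. Suppose that books $C_k$ converge to
the support of a book cone. Then, along a subsequence, there are hyperplanes
$P_k\supset L_k$ with
\begin{equation}\label{flat}
|C_k-P_k|\le c\,\eps(C_k).
\end{equation}
Here and below, for closed sets $E,F$ and closed cones $C,C'$,
\[
d_{x,s}(E,F)=\sup_{B_s(x)}|\dist(\cdot,E)-\dist(\cdot,F)|,\qquad
|C-C'|=d_{0,1}(C,C').
\]
Inequality \eqref{flat} is trivial unless $\eps(C_k)\to0$. In that case the limit
is a whole hyperplane, so $C_k$ has pages on both sides of $L_k$.

\begin{lem}\label{lem:book}
\begin{itemize}
\item[(i)] If $C,C'$ are closed cones and $|x|\le R$, then
$|C-C'|\le2R^{-1}d_{0,4R}(x+C',C)$.
\item[(ii)] If $C$ is an $m$-book and $|\xi|\le s/2$, then
$\|\xi\|_C\le c\,d_{0,s}(\xi+C,C)$.
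\item[(iii)] If $C$ satisfies \eqref{flat}, the Hausdorff distance between
$\xi+C$ and $C$ is at most $c\|\xi\|_C$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $a,a'$ be the distance functions of $C,C'$, and let
$\delta=d_{0,4R}(x+C',C)$. For $|y|\le3R$ we have $|a'(y)-a(y+x)|\le\delta$. By
homogeneity also $|a'(y)-a(y+2x)|\le2\delta$. Hence $|a(y)-a(y+x)|\le3\delta$ on
$B_{2R}$, and so $|a-a'|\le4\delta$ there.

(ii) Let $\delta=d_{0,s}(\xi+C,C)$. The segment $\xi+[0,s/2]e_j$ lies within
$\delta$ of $C$. So, for some $i$, we have $|(\xi+te_j)\cdot n_i|\le\delta$ on an
interval of length $s/2m$. This gives $|e_j\cdot n_i|\le c\delta/s$ and
$|\xi\cdot n_i|\le c\delta$, and hence $|\xi\cdot n_j|\le c\delta$.

(iii) We may take $\xi\in L^\perp$. For $t\ge|\xi|$ the point $\xi+te_j$ is
within $\|\xi\|_C$ of the $j$th page. For $t\le|\xi|$ it is within $\|\xi\|_C$ of
the line $\R e_j$. By \eqref{flat} it is then within
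$\|\xi\|_C+c\,\eps(C)|\xi|\le c\|\xi\|_C$ of $C$. Now replace $\xi$ by $-\xi$.
\end{proof}

We shall apply the following observation to the polar angle about a spine.
\begin{equation}\label{angle}
\parbox{0.85\textwidth}{A continuous function on a connected set which stays
within $\delta$ of $m$ given values has oscillation at most $2m\delta$.}
\end{equation}

\section{Local consequences of the first variation bound}

In a chart, let $\Mc$ be the Euler--Lagrange operator of area for graphs. Thus
$\Mc u=\dv(Du/\sqrt{1+|Du|^2})$ in the Euclidean case. For $u,u'\in C^{1,\eta}$
we have $\Mc u-\Mc u'=\Lc(u-u')$, where
\[
\Lc w=\dv(aDw+bw)+b'\cdot Dw+b''w,
\]
$a$ is uniformly elliptic, $a$ and $b$ are H\"older continuous, and $b',b''$ are
bounded. We need Hopf's lemma in a quantitative form.

\begin{lem}\label{lem:hopf}
There are $r_0,c>0$, depending on $\Lc$, with the following property. Let
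$r\le r_0$, and let $0\le w\in C^1(\overline{B_r})$ solve $\Lc w=f\in L^p$ in
$B_r$. If $w=|Dw|=0$ at some point of $\partial B_r$, then
\[
\inf_{B_{r/2}}w\le cr^{1+\alpha}\|f^+\|_{L^p(B_r)},\qquad
\sup_{B_{r/2}}(w+r|Dw|)\le cr^{1+\alpha}\|f\|_{L^p(B_r)}.
\]
\end{lem}

\begin{proof}
After scaling to $r=1$, $\Lc$ is a small perturbation of an operator with
constant coefficients and no lower order terms. So it obeys the maximum
principle. Solve $\Lc\psi=f^+$ with $\psi=0$ on $\partial B_1$; then
$\|\psi\|_{C^1}\le c\|f^+\|_{L^p}$ \cite[Section 8.11]{GT}. The function
$h=w-\psi$ is a non-negative supersolution.

Let $\chi$ solve $\Lc\chi=0$ in $B_1\setminus B_{1/2}$, with values $1$ on
$\partial B_{1/2}$ and $0$ on $\partial B_1$. It is $C^1$-close to the solution
for constant coefficients, so $|D\chi|\ge1/c$ on $\partial B_1$. We have
$h\ge\chi\inf_{B_{1/2}}h$, and $Dh=-D\psi$ at the given boundary point. This
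gives the first estimate. The second follows from Harnack's inequality and
interior gradient estimates.
\end{proof}

The next lemma is a removability statement of Rad\'o type. For stationary unions
of $C^{1,\eta}$ graphs, not necessarily ordered, see Luchese \cite{Luc26}.

\begin{lem}\label{lem:rado}
Let $V=\sum_{j=1}^q|\graph u_j|$ satisfy (a1), with $u_1\le\dots\le u_q$ in
$C^{1,\eta}$. Suppose that the $u_j$ all agree on a closed set $F$ and are in
$W^{2,p}_{\rm loc}$ off $F$. Then they are in $W^{2,p}_{\rm loc}$ everywhere.
\end{lem}

\begin{proof}
Let $w=u_j-u_1$ and $d=\dist(\cdot,F)$. Off $F$ we have $\Lc w=f$, where
$f\in L^p$ by (a1). Put $f=0$ on $F$. As $w=|Dw|=0$ on $F$, Lemma \ref{lem:hopf}
gives
\[
(w+|Dw|)(y)\le c\,d(y)\Big(d(y)^{-n}\int_{B_{d(y)}(y)}|f|^p\Big)^{1/p}
\]
for small $d(y)$. Multiply a test function by a cutoff that vanishes on
$\{d\le s\}$ and equals $1$ on $\{d\ge2s\}$. By H\"older's inequality and
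Fubini's theorem, the term containing the derivative of the cutoff is at most
\[
cs^{-1}\int_{\{s<d<2s\}}(w+|Dw|)\le c\,|\{s<d<2s\}|^{1-1/p}\|f\|_{L^p},
\]
which tends to $0$ with $s$. So $\Mc u_j-\Mc u_1=f$ across $F$. Testing (a1) with
vertical vector fields gives $\sum_j\Mc u_j\in L^p$. Hence each $\Mc u_j$ is in
$L^p$, and elliptic regularity applies.
\end{proof}

\section{Local consequences of stability}\label{sec:stab}

\begin{prop}\label{prop:SS}
Let $V_k\to\bC$ be an admissible sequence in $B_1$. Suppose that $\spt\|\bC\|$ is
a book intersected with $B_1$, and that $\Hc^{n-2}(\Sigma(V_k))=0$. Then
$\bC=q|P|$ for a hyperplane $P$ and an integer $q$.

Moreover, let $r<1$ and let $P_k\to P$ be affine $n$-planes. For large $k$, $V_k$
agrees in $B_r$ with a sum of $q$ ordered graphs over $P_k$, whose $W^{2,p}$
norms are at most $c(\sup_{M_k}\dist(\cdot,P_k)+\kappa_k)$.
\end{prop}

\begin{proof}
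We mostly drop the index $k$. Integrals are taken against $\|V'\|$.

\emph{Step 1: test functions.} Inequality \eqref{stab} and the Michael--Simon
inequality \cite[18.6]{Sim83} hold for continuous functions $\zeta$ with compact
support in $\sh V$ that are $W^{1,p}$ on each sheet. To see this, use a partition
of unity to work in one chart $(y,t)$, with sheets $u_j$ of $V'$. Put
$\zeta_j=\zeta(\cdot,u_j)$. The continuous function $\zeta_{j+1}-\zeta_j$
vanishes on $\{u_j=u_{j+1}\}$. By truncating and mollifying, we approximate it in
$W^{1,p}$ by a smooth $\delta_j$ that vanishes near this set. Let $\tilde\zeta_1$
be a mollification of $\zeta_1$, and let $\chi$ be smooth, equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1,\infty)$. Then
\[
\tilde\zeta_1(y)+\sum_j\delta_j(y)\,\chi\Big(\frac{t-u_j}{u_{j+1}-u_j}\Big)
\]
is an ambient $C^1$ function that approximates $\zeta$ on every sheet.

Since $\Hc^{n-2}(\Sigma(V))=0$, there are cutoffs that vanish near $\Sigma(V)$,
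tend to $1$ almost everywhere, and have Dirichlet integrals tending to $0$. We
use them without further mention.

\emph{Step 2: a Caccioppoli inequality.} Fix a unit vector $e\in\R^{n+1}$. On a
sheet with unit normal $\nu$ in $N$, put $f=\nu\cdot e$, $\vt=\sqrt{1-f^2}$,
$h=\operatorname{tr}A$ and $b=|h|+\kappa$. The function $\vt$ is well defined and
continuous on $\sh V$. Let $e^\top$ be the tangential part of $e$. Then
$|e^\top|\le\vt$ and $\nabla f=Ae^\top+O(\kappa\vt)$. A trace-free symmetric
matrix $A^\circ$ has operator norm at most $(1-\frac1n)^{1/2}|A^\circ|$.
Therefore, on $\{\vt>0\}$,
\begin{equation}\label{kato}
|\nabla f|^2+|\nabla\vt|^2=\vt^{-2}|\nabla f|^2\le(1-\tfrac1n)|A|^2+cb(|A|+b).
\end{equation}
The Codazzi equation gives
$\dv((A-hI)e^\top)=-(|A|^2-h^2)f+O(\kappa|A|+\kappa^2)$. By approximation this
holds weakly on $W^{2,p}$ sheets. Hence
\begin{equation}\label{jac}
\dv(\nabla f+Y)=-|A|^2f+E,\qquad|Y|\le cb\vt,\quad|E|\le cb(|A|+b).
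\end{equation}

For $0<t\le1/4n$ set $\sigma=(1-t/\vt)_+$, $\Phi=\vt\sigma^2$ and
$G=\Phi\Phi'/\vt$, regarded as functions of $\vt$. Direct computation gives
\[
G=\sigma^3(2-\sigma),\quad\Phi\Phi''=2\sigma^2(1-\sigma)^2,\quad
\Phi^2-G\vt^2=-2t\vt\sigma^3\ge-2tG,\quad\vt|G'|\le6\sigma^2.
\]
Use $\Phi\phi$ in \eqref{stab}. Test \eqref{jac} with $\psi=Gf\phi^2$ on each
sheet and sum; the result does not depend on the sign of $\nu$, so it globalises
by a partition of unity. Since $f\nabla f=-\vt\nabla\vt$, this identity
eliminates the term $\int\Phi\Phi'\nabla\vt\cdot\nabla\phi^2$. Using
$\Phi'^2-\vt G'=G-\Phi\Phi''$, we find
\begin{multline*}
\int\Big[(\Phi^2+Gf^2)|A|^2-G(|\nabla f|^2+|\nabla\vt|^2)
+\Phi\Phi''|\nabla\vt|^2\Big]\phi^2\\
\le\int\Phi^2(|\nabla\phi|^2+W\phi^2)+|Y||\nabla\psi|+|E||\psi|.
\end{multline*}
We have $\Phi^2+Gf^2\ge(1-\frac1{2n})G$. So by \eqref{kato} the bracket is at
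least
\[
c^{-1}(\sigma^3|A|^2+\sigma^2|\nabla\vt|^2)-c\sigma^3b^2;
\]
for the gradient term treat $\sigma\le\frac12$ and $\sigma>\frac12$ separately.
Also
\[
|Y||\nabla\psi|+|E||\psi|\le cb\big(\sigma^2|\nabla\vt|\phi^2
+\sigma^3(|A|+b)\phi^2+\sigma^3|\phi||\nabla\phi|\big).
\]
Young's inequality now gives
\begin{equation}\label{DG}
\int\sigma^2|\nabla\vt|^2\phi^2\le c\int_{\{\vt>t\}}|\nabla\phi|^2+(b^2+W)\phi^2
\qquad\text{for }\phi\in C_c^1(B_1).
\end{equation}

\emph{Step 3: the planar case.} If the book lies in a hyperplane $P$, then
$\bC=q|P|$ by the constancy theorem. Take $e\perp P$, a small $d>0$, and
$r<r'<r''<1$. Put
\[
t_i=d(1-2^{-i-1}),\quad r_i=r'+2^{-i}(r''-r'),\quad
a_i=\|V'\|(\{\vt>t_i\}\cap B_{r_i}).
\]
With $t=t_i$ we have $\sigma\ge2^{-i-2}$ on $\{\vt>t_{i+1}\}$. So \eqref{DG} and
H\"older's inequality bound the integral of $|\nabla\vt|^2$ over
$\{\vt>t_{i+1}\}\cap B_{r_{i+1}}$ by $c^{i+1}a_i^{1-2/p}$. The Michael--Simon
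inequality, applied to a cutoff of $(\vt-t_{i+1})_+$, gives
\[
a_{i+2}^{1-1/n}\le c^{i+1}a_i^{1-1/p}.
\]
As $p>n$, we get $a_{2i}\to0$ provided $a_0$ is small. This is so for large $k$,
by varifold convergence. Thus $\vt\le d$ on $\sh V\cap B_{r'}$.

The projection of $\Sigma(V)$ to $P$ is $\Hc^{n-2}$-null, so its complement in a
ball is connected. Over that complement $V$ is a sum of a fixed number of ordered
graphs of slope at most $2d$, and mass convergence shows that the number is $q$.
These graphs extend as Lipschitz graphs. Their mean curvature remains in $L^p$,
because $\Hc^{n-1}$-null sets are removable for Lipschitz solutions. Hence they
are of class $W^{2,p}$. As a graph over $P_k$ with values in $P_k^\perp$, each
solves $g^{ij}D_{ij}U=O(|\bH|)$ with $g^{ij}$ close to $\delta^{ij}$. The
interior $L^p$ estimate gives the stated bound.

\emph{Step 4: there is no other case.} Suppose that two pages span distinct
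hyperplanes $P_1,P_2$, with corresponding functions $\vt_1,\vt_2$. Fix $\delta>0$
much smaller than the angle between them. By Step 3 the convergence is $C^1$ away
from the spine. By \eqref{stab} the integrals $\int_{B_{3/4}}|A|^2$ are bounded.
So, by \eqref{kato},
\[
\limsup_k\int_{\{|z|\le4\tau\}\cap B_{3/4}}|\nabla\vt_i|\le c\tau^{1/2}.
\]
Take $\tau$ small and $k$ large. Cover $\{\vt_i<2\delta\}$ by countably many
sheets that are graphs over $P_i$. By the coarea formula there is
$y\in L\cap B_{1/2}$ such that the slice $T=M\cap\{(z,y):|z|\le4\tau\}$ misses
$\Sigma(V)$, $\vt_i$ is absolutely continuous along the slices of those sheets,
and $\int_T|\nabla\vt_i|\,d\Hc^1<\delta$ for $i=1,2$.

Then $\vt_i$ omits on $T$ some value $\delta_i\in(\delta,2\delta)$, so
$T_i=T\cap\{\vt_i<\delta_i\}$ is compact. Each point of $T_i$ with $|z|<4\tau$ is
interior to an arc in $T_i$ that is a graph of slope at most $3\delta$ over the
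line $P_i\cap L^\perp$. Start near the $i$th page at $|z|=2\tau$ and continue
such arcs. We obtain a curve in $T_i$ that crosses the disc $\{|z|\le\tau\}$
within $c\delta\tau$ of that line. The two curves meet. At a common point both
$\vt_1$ and $\vt_2$ are less than $2\delta$, which is impossible.
\end{proof}

\section{Proof of the regularity theorem}

\subsection{The induction scheme}

We prove the following statement for every integer $m\ge2$.

\medskip
\noindent$({\rm P}_m)$ \emph{If $V_k\to\bC$ is an admissible sequence in $B_1$
and $\bC$ is a book cone of density $m/2$, then
$\Sigma(V_k)\cap B_{1/8}=\emptyset$ for large $k$.}
\medskip

By Proposition \ref{prop:SS}, $\bC$ is then a hyperplane with multiplicity, and
$W^{2,p}$ estimates hold. So $({\rm P}_m)$ serves as both a sheeting theorem and
a minimum distance theorem. The case $m=2$ is Allard's theorem. From now on fix
$m\ge3$, assume $({\rm P}_{m'})$ for all $m'<m$, and put
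\[
K=\{x:\Theta(x)\ge m/2\}.
\]
This set is closed.

\begin{lem}\label{lem:ind}
\begin{itemize}
\item[(i)] Let $V_k\to V$, where the $V_k$ are $\kappa$-admissible for a fixed
$\kappa$. Suppose that one tangent cone to $V$ at $x$ is a book cone of density
less than $m/2$. Then that cone is planar. Moreover, in a fixed neighbourhood of
$x$ and for large $k$, the $V_k$ are sums of ordered graphs bounded in $W^{2,p}$.
\item[(ii)] If $V$ is admissible, then $\Sigma(V)\setminus K$ is empty for
$n\le6$, has no accumulation point outside $K$ for $n=7$, and has dimension at
most $n-7$ in general.
\end{itemize}
\end{lem}

\begin{proof}
(i) Otherwise a diagonal sequence of rescalings of the $V_k$ is an admissible
sequence that converges to the tangent cone and contradicts $({\rm P}_{m'})$ or
Proposition \ref{prop:SS}.

(ii) Consider the cones of density less than $m/2$ that are limits of admissible
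sequences in all balls. This class is closed under taking tangent cones. Let
$\bC$ be such a cone, with a planar tangent cone at $y$. By (i) and the maximum
principle, $\bC$ is a smooth embedded minimal hypersurface near $y$. The
integral $\int|A|^2\phi^2$ is lower semicontinuous under weak $W^{2,p}$
convergence, and the limiting number of sheets of $V'_k$ is locally constant. So
\eqref{stab} shows that the set of such points $y$ is a stable hypersurface.

Among the non-planar cones of the class, choose one whose subspace of translation
invariance has the largest dimension $d$. By (i), $d\le n-2$. At points off this
subspace all tangent cones are planar. So the cone is $\bC_0\times\R^d$, where
$\bC_0$ is smooth, embedded and stable away from the origin. An embedded link of
dimension one is a single great circle. Together with Simons' theorem
\cite{JSim68} this gives $n-d\ge7$.

By (i), no tangent cone at a point of $\Sigma(V)\setminus K$ is planar. Almgren's
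stratification \cite{Whi97} now gives the dimension bound, and emptiness for
$n\le6$. If $n=7$ and points $x_i\in\Sigma(V)$ accumulate at $x\notin K$, rescale
about $x$ by $|x_i-x|$. The limit cone is smooth away from the origin, which
contradicts (i).
\end{proof}

In particular, Proposition \ref{prop:SS} applies in any ball that does not meet
$K$.

\subsection{Structure near a non-planar book}

\begin{lem}\label{lem:gap}
For $\tau\in(0,\frac1{10}]$ there are $\delta,c>0$ with the following property.
Let $V$ be $\kappa$-admissible in $B_8$, with $0\in K$ and
$\|V\|(B_8)\le(\frac m2+\delta)\omega_n8^n$. Let $C$ be an $m$-book with spine
$L$. Suppose that
\[
e:=d_{0,4}(M,C)+\kappa<\delta\,\eps(C)
\]
and that $K\cap B_4$ lies within $\delta$ of $L$. Then:
\begin{itemize}
\item[(i)] $B_\tau(y)$ meets $K$ for every $y\in L\cap B_2$;
\item[(ii)] in $B_3\cap\{|z|>\tau\}$, $V$ is a sum of $m$ graphs over pages of
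$C$ (repetitions allowed), with $W^{2,p}$ norms at most $ce$.
\end{itemize}
\end{lem}

\begin{proof}
Take a sequence of counterexamples with $\delta\to0$. By monotonicity, a
subsequence converges to a book cone $\bC$ of density $m/2$, supported on
$\lim C_k$.

(ii) By Proposition \ref{prop:SS}, away from the spine $V_k$ is a sum of $m$
ordered graphs that converge in $C^1$ to the pages of $\bC$. On each graph the
polar angle stays within $ce_k$ of the angles of the pages of $C_k$. By
\eqref{angle}, each graph lies within $ce_k$ of a single page. The interior
$L^p$ estimate gives (ii).

(i) Suppose that $B_\tau(y_k)$ misses $K_k$, and let $y_k\to y$. By Proposition
\ref{prop:SS}, $\bC$ is planar, so $\eps_k=\eps(C_k)\to0$. By the same
proposition and \eqref{flat}, near $y_k$ the varifold $V_k$ is a sum of ordered
graphs over $P_k$ with norms at most $c\eps_k$.

Divide the heights by $\eps_k$. Since $e_k=o(\eps_k)$, the graphs converge to
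ordered harmonic functions. The union of their graphs is, near $y$, the limit of
the books $C_k$ stretched in the same way. So these functions all vanish at $y$,
and they coincide by the maximum principle. The limit book is therefore smooth at
a point of its spine, so it is a hyperplane. This means that
$\eps(C_k)=o(\eps_k)$, which is absurd.
\end{proof}

\subsection{The blow-up argument}

For $x\in K$ define
\[
\beta(x,s)=s^{-1}\inf\{d_{x,s}(M,x+C):C\subset T_xN\text{ an $m$-book}\}.
\]
Note that $\beta\le1$.

\begin{prop}\label{prop:liou}
There is $\eta\in(0,\min\{\alpha,\frac12\}]$ such that no $\kappa$-admissible
varifold in $B_{4/\eta}$ has all of the following properties: $0\in K$;
$0<\beta(0,1)\le\eta$; $\kappa\le\eta\beta(0,1)$; and, for all
$x\in K\cap B_{1/\eta}$ and $0<s\le1/\eta$,
\[
\|V\|(B_s(x))\le(\tfrac m2+\eta)\omega_ns^n,\qquad
\beta(x,s)\le2\beta(0,1)\max\{s^\eta,s^{-\eta}\}.
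\]
\end{prop}

\begin{proof}
Otherwise there are such varifolds $V_k$ with $\eta_k\to0$. We pass to
subsequences freely, and write $\beta$ for the value of $\beta(0,1)$ for $V_k$.
Thus $\beta\to0$ and $\kappa_k=o(\beta)$. The $V_k$ converge to a book cone $\bC$
of density $m/2$. We shall find $m$-books $C_k'$ with
\begin{equation}\label{goal}
d_{0,1}(M_k,C'_k)=o(\beta),
\end{equation}
which contradicts the definition of $\beta$.

\medskip\noindent\emph{Step 1: one book at all scales.}
Let $C_{x,s}$ be an $m$-book that attains $\beta(x,s)$, and put $C_k=C_{0,1}$.
For $s\le s'\le2s$, the triangle inequality gives
$|C_{x,s}-C_{x,s'}|\le c\beta\max\{s^{\eta_k},s^{-\eta_k}\}$. For
$x\in K_k\cap B_R$, Lemma \ref{lem:book}(i) gives
$|C_{x,8R}-C_{0,4R}|\le c_R\beta$. Summing over dyadic scales, we find that for
every $\gamma\in(0,\frac14]$, every $R\ge1$ and all large $k$,
\begin{align}
d_{0,R}(M_k,C_k)&\le c_\gamma\,\beta R^{1+\gamma},\label{big}\\
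d_{x,s}(M_k,x+C_k)&\le c_{\gamma,R}\,\beta s^{1-\gamma}
\qquad(x\in K_k\cap B_R,\ 0<s\le R).\label{small}
\end{align}
Let $\eps=\eps(C_k)$. We may assume that either $\eps\le c\beta$ or
$\beta/\eps\to0$.

\medskip\noindent\emph{Step 2: the coarse case $\eps\le c\beta$.}
By \eqref{flat} and a rotation, \eqref{big} and \eqref{small} hold with
$P=\R^n\times\{0\}$ in place of $C_k$. Thus $\bC=q|P|$ and $m=2q$. Let
$Z\subset P$ be the local Hausdorff limit of the sets $K_k$; it contains $0$. By
Proposition \ref{prop:SS}, over compact subsets of $P\setminus Z$ the varifold
$V_k$ is a sum of $q$ ordered graphs. Their heights, divided by $\beta$, converge
in $C^1$ to harmonic functions $v_1\le\dots\le v_q$.

By \eqref{small} and a diagonal argument, if $x_k\in K_k$ tends to $z\in Z$ then
$x_k^{n+1}/\beta$ has a limit that depends only on $z$. Define every $v_j(z)$ to
be this limit. Then $v=(v_1,\dots,v_q)$ is continuous, and for every $\gamma$
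\begin{equation}\label{vgrowth}
|v(y)-v(z)|\le c|y-z|^{1-\gamma}\ \text{ locally, for }z\in Z,\qquad
|v(y)|\le c(1+|y|)^{1+\gamma}.
\end{equation}
The sets $M_k$, with $x^{n+1}$ divided by $\beta$, converge locally to
$\bigcup_j\graph v_j$.

For $\phi\in C_c^\infty(P)$, the field $X=\phi\,e_{n+1}-x^{n+1}D\phi$ satisfies
$\dv_SX=-x^{n+1}\dv_SD\phi$ on every $n$-plane $S$. Use $X$ in the first
variation and divide by $\beta$. In the limit, $\int\sum_jv_j\,\Delta\phi=0$. So
$\sum v_j$ is harmonic, and it is linear by \eqref{vgrowth}. After rotating $P$
by $O(\beta)$ we may assume $\sum v_j=0$. Then $v=0$ on $Z$.

Let $Z_s$ be the $s$-neighbourhood of $Z$ in $P$, and work in a fixed ball. Over
$Z_s$ we have $|x^{n+1}|\le\lambda:=c\beta s^{1-\gamma}$ on $M_k$ for large $k$.
Use the field $\phi\,T(x^{n+1})e_{n+1}$ in the first variation. Here $\phi$ is a
cutoff, and $T$ is non-decreasing, with $|T|\le2\lambda$ and $T'=1$ on
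$[-\lambda,\lambda]$. We have
$\tilt_P^2\le c(|\nabla x^{n+1}|^2+\kappa_k^2)$, and
$\int\tilt_P^2\le c\beta^2$ by \eqref{cacc}. Hence
\begin{equation}\label{noconc}
\limsup_k\beta^{-2}\int_{\pi_P^{-1}(Z_s)}\tilt_P^2\,d\|V_k\|\le cs^{1-\gamma}.
\end{equation}
Also $Dv$ is locally square integrable on $P\setminus Z$. Since $v$ is continuous
and vanishes on $Z$, it lies in $W^{1,2}_{\rm loc}(P)$. Each $v_j$ is harmonic
where it is non-zero, so testing with truncations of $v_j$ gives
\begin{equation}\label{outer}
\int|Dv|^2\phi=-\int\sum_jv_j\,Dv_j\cdot D\phi.
\end{equation}

Now let $X\in C_c^\infty(P;P)$, extended independently of the other coordinates.
Perpendicularity gives $\int\bH\cdot X\,d\|V_k\|=O(\kappa_k\beta)=o(\beta^2)$.
Let $J$ be the Jacobian of $\pi_P$ on $T_xV_k$. Then
\[
\int J\dv X\,d\|V_k\|=\int_P(\theta_k-q)\dv X .
\]
We have $\theta_k=q$ off $Z_s$. Cover $Z_s$ by balls of radius $s$ with bounded
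overlap, and apply \eqref{alm} and \eqref{noconc}. As $\kappa_k^p=o(\beta^2)$ and
$s$ is arbitrary, the last integral is $o(\beta^2)$.

The difference $\dv_{V_k}X-J\dv X$ is $O(\tilt_P^2)$. On the graph of $u$ it
contributes $\int(\frac12|Du|^2\dv X-Du\cdot DX\,Du)$, up to $o(\beta^2)$. Divide
the first variation identity by $\beta^2$ and use \eqref{noconc} once more. This
gives
\begin{equation}\label{inner}
\int|Dv|^2\dv X-2\sum_jDv_j\cdot DX\,Dv_j=0.
\end{equation}

Suppose $v\not\equiv0$. For $z\in Z$ put
\[
\mathsf H(r)=r^{1-n}\int_{\partial B_r(z)}|v|^2,\qquad
\mathsf N(r)=\frac{r^{2-n}}{\mathsf H(r)}\int_{B_r(z)}|Dv|^2.
\]
Identities \eqref{outer} and \eqref{inner} are all that is used in the proof of
Almgren's frequency monotonicity \cite[Section 3.4]{DS11}. So $\mathsf H>0$,
$r\mathsf H'=2\mathsf N\mathsf H$, and $\mathsf N$ is non-decreasing. Moreover
$\mathsf N$ is constant only if $v$ is homogeneous about $z$. Since $\gamma$ in
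\eqref{vgrowth} is arbitrary, $\mathsf N(0+)\ge1$ and $\mathsf N(\infty)\le1$.

Thus $v$ is homogeneous of degree one about every point of $Z$. It is therefore
invariant under translation along the linear span $L$ of $Z$, and harmonic off
$L$. If $\dim L\le n-2$, then $L$ is removable and the $v_j$ are linear. Being
ordered with sum zero, they vanish, a contradiction. If $L=P$, then again $v=0$.
So $\dim L=n-1$, and each $v_j$ is linear on both sides of $L$.

Whether or not $v\equiv0$, the set $C_k'=\bigcup_j\graph(\beta v_j)$ is thus an
$m$-book. It is within $o(\beta)$ of $M_k$ off $Z_s$. Over $Z_s$ it is within
$c\beta s^{1-\gamma}$ of $M_k$, by \eqref{small}. This proves \eqref{goal}.

\medskip\noindent\emph{Step 3: the fine case $\rho:=\beta/\eps\to0$.}
Take $\gamma=\frac14$, and rotate so that the spine $L$ of $C_k$ is fixed. For
$x,x'\in K_k\cap B_R$, \eqref{small} and Lemma \ref{lem:book}(ii) give
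\begin{equation}\label{spine}
\eps\dist(x-x',L)\le\|x-x'\|_{C_k}\le c\beta|x-x'|^{3/4}.
\end{equation}
So Lemma \ref{lem:gap} applies at every fixed scale, with $\tau$ as small as we
wish. In particular $K_k\to L$. Away from $L$, $V_k$ is a sum of $m$ graphs
\[
\{te_j+y+u_j(t,y)n_j\},\qquad j=1,\dots,m,
\]
where $e_j$ and $n_j$ belong to pages of $C_k$, repetitions allowed. By
\eqref{angle} the page assigned to a graph can be kept the same as the region
grows. Every page of $C_k$ is within $c\beta$ of an assigned one, so we discard
those not assigned.

The functions $u_j/\beta$ converge in $C^1_{\rm loc}(\{t>0\})$ to harmonic
functions $w_j$. Apply \eqref{angle} and \eqref{big} along the polygonal path
through $(1,0)$, $(R,0)$, $(R,y)$ and $(t,y)$. This gives $|w|\le cR^{5/4}$ on
$\{t>0\}\cap B_R$ for $R\geq1$, with $c$ independent of $R$.

\smallskip\emph{Boundary values.} Let
$E_k=\{(\xi\cdot n_j)_j:\xi\in L^\perp\}\subset\R^m$. These two-dimensional
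subspaces converge to a subspace $E$. Let $x=(\xi,y)\in K_k\cap B_R$, fix
$s\in(0,1)$, and let $|y'-y|\le s$. Follow the $j$th graph over
$\{(t,y'):s\le t\le1\}$. By \eqref{small}, its polar angle about $x+L$ stays
within $c\beta s^{-1/4}$ of the angles of the pages. At $t=1$ it is within
$c\beta$ of the angle of $e_j$, by \eqref{spine}. So \eqref{angle} gives
\begin{equation}\label{bdry}
|u_j(s,y')-\xi\cdot n_j|\le c\beta s^{3/4}.
\end{equation}
Hence $w$ extends continuously to $\{t=0\}$, with $w(0,y)\in E$ and $w(0,0)=0$.
Moreover $|Dw|\le ct^{-1/4}$ locally, so $w\in W^{1,2}$ up to the boundary.

\smallskip\emph{The balancing condition.} Let $a\in E$ be a unit vector. Choose
$\xi=\xi_k\in L^\perp$ with $(\xi\cdot n_j)_j\to a$; then $|\xi|\le c/\eps$. Let
$\phi=\phi(|z|,y)$ be smooth, compactly supported, and independent of $|z|$ near
$z=0$, with $\int_L\phi(0,y)\,dy=0$. We use $X=\phi\,\xi$ in the first variation.
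Write $\perp$ for the component normal to $T_xV_k$, and let $P_k$ be as in
\eqref{flat}. Then $\dist(\xi,P_k)\le c$, so
\[
|\xi^\perp|\le c\,(1+\eps^{-1}\tilt_{P_k}).
\]
For $x\in K_k\cap B_R$ and $\rho^2\le s\le R$, \eqref{small} shows that
$M_k\cap B_{2s}(x)$ lies within $c\eps s$ of $x+P_k$. So \eqref{cacc} gives
\begin{equation}\label{core}
\int_{B_s(x)}\big(|\xi^\perp|^2+\eps^{-2}\tilt_{P_k}^2\big)\,d\|V_k\|\le cs^n.
\end{equation}
In particular $\int\bH\cdot X=\int\phi\,\bH\cdot\xi^\perp=o(\beta)$.

Fix a small $\tau$. On the $j$th graph,
$x\cdot\xi=(\xi\cdot e_j)t+(\xi\cdot n_j)u_j$ and $|z|=t+O(\beta^2)$. So its part
over $\{t>\tau\}$ contributes to $\int\dv_{V_k}X$ the amount
\[
(\xi\cdot e_j)\int_{t>\tau}\partial_t\phi
+(\xi\cdot n_j)\int_{t>\tau}Du_j\cdot D\phi+O(|\xi|\beta^2).
\]
The first integral is $-\int_L\phi(0,y)\,dy=0$, and $|\xi|\beta^2=o(\beta)$.

On the rest of $M_k\cap\spt\phi$ we have $d:=\dist(\cdot,K_k)\le3\tau$ and
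$D\phi\in L$. Hence $|\dv_{V_k}X|\le|(D\phi)^\perp||\xi^\perp|$ there. By
\eqref{spine}, for $s\ge\rho^2$ an $s$-separated subset of $K_k\cap B_R$ projects
to an $s/2$-separated subset of $L$. So $\{d\le s\}\cap\spt\phi$ is covered by
$cs^{1-n}$ balls of radius $3s$ centred on $K_k$, and has mass at most $cs$.
Since $|(D\phi)^\perp|\le c\tilt_{P_k}$, \eqref{core} shows that
$\{d\le\rho^2\}$ contributes at most $c\eps\rho^2=o(\beta)$.

Now let $x\in M_k$ have $d=d(x)\in[\rho^2,3\tau]$, and let $x_0\in K_k$ be a
nearest point. Since $\beta d^{-1/4}\le\eps\rho^{1/2}$, \eqref{small} and
\eqref{spine} allow us to apply Lemma \ref{lem:gap} to $(V_k)_{x_0,d}$, with the
parameter $\frac1{10}$. By part (i), $\dist(x,x_0+L)\ge d/2$; otherwise $K_k$
would contain a point nearer to $x$ than $x_0$. By part (ii), $T_xV_k$ is within
$c\beta d^{-1/4}$ of the hyperplane of a page. Therefore
$|(D\phi)^\perp|\le c\beta d^{-1/4}$ and $|\xi^\perp|\le c$. Summing dyadically
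in $d$, these points contribute at most $c\beta\tau^{3/4}$.

Divide by $\beta$, let $k\to\infty$ and then $\tau\to0$. We obtain
\[
\int_{t>0}D(a\cdot w)\cdot D\phi=0\qquad
\text{whenever }\int_L\phi(0,y)\,dy=0.
\]
The restriction that $\phi$ be independent of $t$ near $t=0$ is removed by
density in $W^{1,2}$.

\smallskip\emph{Conclusion.} For $a\in E$, it follows that $a\cdot w$ has
constant normal derivative on $\{t=0\}$. After subtracting a multiple of $t$, it
has an even harmonic extension. For $a\perp E$, the function $a\cdot w$ has an
odd harmonic extension. The growth bound and Liouville's theorem give
$w(t,y)=tb+\Lambda y$, with $b\in\R^m$ and $\Lambda:L\to E$ linear.

Define linear maps $\Lambda_k:L\to L^\perp$ by
$(\Lambda_ky\cdot n_j)_j=\beta\,\pi_{E_k}\Lambda y$. Then $|\Lambda_k|\le c\rho$.
Let $C_k'$ be the $m$-book with pages
\[
\{y+\Lambda_ky+t(e_j+\beta b_jn_j):y\in L,\ t\ge0\}.
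\]
Fix $s>0$. In $B_2\cap\{|z|\ge s\}$ this book is within $o(\beta)$ of $M_k$, by
the convergence of $u_j/\beta$. The remainder of $B_2$ is covered by balls
$B_{2s}(x)$ with $x=(\xi,y)\in K_k$. For $|y'-y|\le2s$, \eqref{bdry} gives
$\|\xi-\Lambda_ky'\|_{C_k}\le c\beta s^{3/4}+o(\beta)$. By Lemma
\ref{lem:book}(iii) and \eqref{small}, in $B_{2s}(x)$ both $C_k'$ and $M_k$ are
within $c\beta s^{3/4}+o(\beta)$ of $x+C_k$, and conversely. As $s$ is arbitrary,
\eqref{goal} follows.
\end{proof}

\subsection{Decay of the excess}

\begin{prop}\label{prop:decay}
Let $V_k\to\bC$ be as in $({\rm P}_m)$. For large $k$,
\[
\beta(x,s)\le s^\eta\qquad\text{for all }x\in K_k\cap B_{1/4}
\text{ and }0<s\le\tfrac1{16}.
\]
\end{prop}

\begin{proof}
The mass ratios of $\bC$ are at most $m/2$ at every point. By monotonicity, the
mass ratios of $V_k$ at points of $K_k\cap B_{1/2}$ and scales at most $\frac14$
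tend uniformly to $m/2$. So every limit of rescalings about such points is a
cone, and the points themselves converge to points of density $m/2$ for $\bC$.
Hence, uniformly for $x\in K_k\cap B_{1/2}$:
\begin{itemize}
\item[(A)] for fixed $R>1$, $\beta(x,Rs)-\beta(x,s)\to0$ uniformly for
$0<Rs\le\frac1{16}$;
\item[(B)] for fixed $s_0>0$, $\beta(x,s)\to0$ uniformly for
$s_0\le s\le\frac1{16}$.
\end{itemize}
Put $\mu_t(s)=\max\{s^\eta,(t^2/s)^\eta\}$, and consider the statement
\[
I(t):\qquad\beta(x,s)\le\mu_t(s)\quad\text{for all }
x\in K_k\cap B_{1/4+\sqrt t}\text{ and }0<s\le\tfrac1{16}.
\]
Fix $R$ with $R^\eta=4$, and then a small $t_0$. For large $k$, $I(t_0)$ holds.
This is trivial for $s\le t_0^2$, where $\mu_{t_0}\ge1$, and follows from (B) for
larger $s$. We show that $I(t)$ implies $I(t/2)$, for all $t\le t_0$ and all $k$
beyond a threshold independent of $t$. Letting $t\to0$ then proves the
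proposition.

Suppose that $I(t)$ holds and that $\beta(x,s)>\mu_{t/2}(s)$ for some
$x\in K_k\cap B_{1/4+\sqrt{t/2}}$. Then $s<t$. Since $\mu_t\le2\mu_{t/2}$, for
all $x'\in K_k\cap B_{1/4+\sqrt t}$ and $s'\le\frac1{16}$ we have
\begin{equation}\label{extremal}
\beta(x',s')\le2\beta(x,s)\frac{\mu_{t/2}(s')}{\mu_{t/2}(s)}
\le2\beta(x,s)\max\{(s'/s)^\eta,(s/s')^\eta\}.
\end{equation}

We claim that $\beta(x,s)\le\eta$. If $Rs\le t/2$, the first inequality in
\eqref{extremal} gives $\beta(x,Rs)\le\frac12\beta(x,s)$, and the claim follows
from (A). If $Rs>t/2$, then $\beta(x,s)\le\mu_t(s)\le(2Rt_0)^\eta\le\eta$, for
$t_0$ small.

For $t_0$ small we also have $4s/\eta\le\min\{\sqrt t-\sqrt{t/2},\frac1{16}\}$.
Finally, $c\kappa_ks^\alpha\le\eta s^\eta\le\eta\beta(x,s)$ for large $k$. So
$(V_k)_{x,s}$ has all the properties excluded by Proposition \ref{prop:liou}.
\end{proof}

\subsection{Completion of the induction}

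Fix a large $k$, and write $V=V_k$. We show that $K\cap B_{1/4}\subset\sh V$.
Lemma \ref{lem:ind}(ii) then gives $\Hc^{n-2}(\Sigma(V)\cap B_{1/4})=0$, and
Proposition \ref{prop:SS} gives $({\rm P}_m)$.

Sum the estimate of Proposition \ref{prop:decay} over dyadic scales, and use
Lemma \ref{lem:book}(i). We obtain $m$-books $C_x$, for $x\in K\cap B_{1/4}$,
such that for nearby points and small scales
\begin{equation}\label{tangent}
d_{x,s}(M,x+C_x)\le cs^{1+\eta},\qquad|C_x-C_{x'}|\le c|x-x'|^\eta.
\end{equation}
Every tangent cone at $x$ is a book cone supported on $C_x$. Its density is a
half-integer close to $m/2$, so it equals $m/2$.

\emph{Every $C_x$ is a hyperplane.} Suppose that $C_{x_0}$ is not. Then the
openings of $C_x$ are bounded below for $x\in K$ near $x_0$. Let $L_x$ be the
spine of $C_x$. By \eqref{tangent} and Lemma \ref{lem:book}(ii),
\[
\dist(x'-x,L_x)\le c|x-x'|^{1+\eta},\qquad|L_x-L_{x'}|\le c|x-x'|^\eta .
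\]
So near $x_0$ the set $K$ is a graph over a closed subset $F$ of $L_{x_0}$.
Moreover, Lemma \ref{lem:gap} applies with $\tau=\frac1{10}$ at all these points
and all small scales $s$, with $e\le cs^\eta$.

If $F$ omitted a point $y$ close to the projection of $x_0$, take $x\in K$ whose
projection is nearest to $y$, at distance $s$. Lemma \ref{lem:gap}(i) for
$V_{x,s}$ would give a point of $F$ nearer still. Hence $K$ is, near $x_0$, a
$C^{1,\eta}$ submanifold $\Gamma$ of dimension $n-1$.

The graphs given by Lemma \ref{lem:gap}(ii) at the various points and scales are
all $C^1$-close to pages of $C_{x_0}$. Ordering them by height over each page, we
join them into $m$ graphs $u_j$. Each is defined over a $C^{1,\eta}$ domain
bounded by the projection of $\Gamma$, and their sum is $V$. Since
$\eta\le\alpha$, the $W^{2,p}$ bound gives $[Du_j]_{C^{0,\eta}}\le c$ on every
ball whose radius is a fixed fraction of its distance to the boundary. A chain of
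such balls shows that $u_j$ is $C^{1,\eta}$ up to the boundary. So $x_0$ is a
classical singularity, contrary to admissibility.

\emph{Every $x_0\in K\cap B_{1/4}$ is sheeted.} We now know that $m=2q$. By
\eqref{tangent}, near $x_0$ the set $K$ is a graph over a closed subset $F$ of
$C_{x_0}$, and $M$ has no other points over $F$. Let $y\notin F$ have distance
$d$ from $F$, and let $x\in K$ project to a nearest point. By \eqref{tangent},
the part of $M$ over $B_{d/2}(y)$ lies in $B_{2d}(x)$, within $cd^{1+\eta}$ of
$x+C_x$. It does not meet $K$. By Proposition \ref{prop:SS}, over $B_{d/4}(y)$
the varifold is a sum of $q$ ordered graphs. Written over $x+C_x$, they have
scale-invariant $W^{2,p}$ norms at most $cd^\eta$.

Together with \eqref{tangent}, this shows that near $x_0$ we have
$V=\sum_{j=1}^q|\graph u_j|$, where the $u_j$ are ordered, of class $C^{1,\eta}$,
and equal on $F$. Lemma \ref{lem:rado} gives $x_0\in\sh V$. This proves
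$({\rm P}_m)$.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
The varifold is locally admissible, and its density is locally bounded. Apply
Lemma \ref{lem:ind}(ii) with $m$ so large that $K$ is empty.
\end{proof}

\section{Proof of the compactness theorem}

By Allard's theorem, a subsequence converges to an integral varifold $V$
satisfying (a1). We may also assume $W_k\|V_k\|\to W\|V\|$, with
$W\in L^{p/2}_{\rm loc}(\|V\|)$. Fix a countable base of balls. By a diagonal
argument, in each of these balls either $Q_k\ge0$ for all large $k$, or this
fails for all large $k$. Let $F$ be the set of points that lie in no ball of the
first kind. Each point of $F$ has arbitrarily small unstable neighbourhoods, so
the index bound makes $F$ locally finite.

Near each point outside $F$, Lemma \ref{lem:ind}(i) applies, now for every $m$.
Classical singularities are not isolated, and their tangent cones are non-planar
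book cones. So $V$ has none. The same lemma gives the convergence of the sheets
on $\sh V\setminus F$.

Let $Q$ be negative definite on a finite-dimensional subspace of
$C^1_c(U\setminus\Sigma(V))$. Points have zero capacity, so we may assume that
its elements vanish near $F$. For large $k$ they are then test functions for
$V_k$. The forms $Q_k$ are bounded on the subspace, and weak $W^{2,p}$
convergence gives $\limsup_kQ_k(\phi)\le Q(\phi)$ for each $\phi$ in it. Hence
$Q_k$ is negative definite on the subspace for large $k$. This proves (c) and the
index bound. \qed

\section{Proof of the theorem on prescribed mean curvature}

In a chart, a graph has mean curvature $g\nu$, for the upward or the downward
normal, exactly when $\Mc u=\tilde g(\cdot,u)$ or $\Mc u=-\tilde g(\cdot,u)$
respectively. Here $\tilde g$ is $g$ times a smooth positive function. We call
these \emph{$+$ solutions} and \emph{$-$ solutions}. As $\tilde g$ is Lipschitz,
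the difference of two solutions of the same sign satisfies an equation $\Lc w=0$.

We first prove the following, without using (a2) or (c$'$).

\medskip\noindent\textbf{Claim.} \emph{Near each $x\in\sh V$, the set $M$ is one
$C^{2,\theta}$ graph or two ordered ones. In the second case, if $g(x)\ne0$, the
coincidence set is null, the upper graph solves $\Mc u=|\tilde g|$, and the lower
one solves $\Mc u=-|\tilde g|$.}

\begin{lem}\label{lem:two}
Let a relatively open part of $\sh V$ be the union of graphs $u_1\le\dots\le u_q$
of class $C^{1,\eta}(\overline\Omega)$ over a connected open set $\Omega$.
Suppose that the Claim holds at its points, and that either $g$ has no zeros or
(b$^*$) holds. Suppose also that all the $u_j$ and $Du_j$ agree at a boundary
point of some ball in $\Omega$. Then this part of $M$ is the union of at most one
$+$ solution $u^+$ and at most one $-$ solution $u^-$ over $\Omega$.
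\end{lem}

\begin{proof}
This part of $M$ is covered by two relatively closed sets $M^\pm$, each of which
is locally a finite union of $\pm$ solutions. Under (b$^*$), sort the sheets of
the immersion according to whether $\nu$ points up or down. If $g$ has no zeros,
use the Claim and (b).

Two solutions of the same sign in $M$ are tangent wherever they meet. By Lemma
\ref{lem:hopf} and the strong maximum principle, they locally coincide or are
disjoint. So each non-empty $M^\pm$ is a finite covering of $\Omega$. The
covering is trivial, because its sheets are ordered by height. Each sheet agrees
to first order, at every point, with one of the $u_j$. It is therefore
$C^{1,\eta}$ on the closure of the given ball. Lemma \ref{lem:hopf}, at the given
boundary point, shows that sheets of the same sign coincide.
\end{proof}

\begin{proof}[Proof of the Claim]
We use induction on $q=\Theta(x)$. Write $V=\sum_{j=1}^q|\graph u_j|$ over a
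small ball $D$, and let $Z=\{u_1=u_q\}$. If $x$ lies over the interior of $Z$, as
it does when $q=1$, use (b) and Schauder theory.

Otherwise, the Claim holds over $D\setminus Z$ by induction. Each component
$\Omega$ of $D\setminus Z$ contains a ball touching $Z$. So Lemma \ref{lem:two}
applies, and $\{u^+,u^-\}=\{u_1,u_q\}$ on $\Omega$. Hence
$M=\graph u_1\cup\graph u_q$ near $x$, and $x$ is a touching singularity. By
(\textbf T) and (\textbf T$_0$), after shrinking $D$ we have $\tilde g=0$ and
$\Mc u_q=0$ almost everywhere on $Z$.

Consider a point of $Z$ where $g\neq0$. If $\Mc u_q=-|\tilde g|$ on a nearby
component of the complement of $Z$, then $\Lc(u_q-u_1)<0$ there. This contradicts
the first estimate in Lemma \ref{lem:hopf}. So near such a point
$\Mc u_q=|\tilde g|$ and $\Mc u_1=-|\tilde g|$ almost everywhere.

It follows that $\Mc u_q=\varsigma\,\tilde g(\cdot,u_q)$ almost everywhere, with
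a sign $\varsigma$ that is locally constant on $\{\tilde g(\cdot,u_q)\neq0\}$.
The right side is then Lipschitz, since $\tilde g(\cdot,u_q)$ vanishes somewhere
on any segment along which the sign changes. So $u_q\in C^{2,\theta}$, and
likewise $u_1\in C^{2,\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pmc}]
By the Claim, $\sh V\subset\text{gen-reg}\,V$. So (c$'$) implies (c), and Theorem
\ref{thm:reg} applies. At a touching point where $g\ne0$, the difference $w$ of
the two graphs has $D^2w\ne0$. The coincidence set lies in $\{Dw=0\}$, so the
implicit function theorem places it in an $(n-1)$-dimensional submanifold.

Now suppose that $g$ has no zeros; locally we may take $g>0$. The measure $\Hc^n$
on $\sh V$ is the weight of a varifold $V'$ as in Remark \ref{rem:V'}. The
immersion is obtained by lifting each disc to the unit tangent bundle of $N$ by
its normal $H/g$. It remains to show that any classical singularity gives rise to
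a strict one.

Move along $\Gamma$ to a point $x_0$ at which the number of distinct tangent
half-planes is locally maximal. Group the $S_j$ by their tangent half-planes at
$x_0$. Near $x_0$, different groups meet only along $\Gamma$, and the members of
one group are tangent along $\Gamma$. After ordering, each group consists of
graphs over a $C^{1,\eta}$ domain $\Omega$, and Lemma \ref{lem:two} applies.

Suppose that both $u^+$ and $u^-$ occur. By the Claim, $\{u^+<u^-\}$ is open and
closed in $\Omega$. By Lemma \ref{lem:hopf} it is not all of $\Omega$. So
$w=u^+-u^-\ge0$. The function $\Lc w$ is continuous and positive up to the
boundary, and $w=|Dw|=0$ on the projection of $\Gamma$. Lemma \ref{lem:hopf}
gives $w\le cd^2$, where $d$ is the distance to that projection.

Suppose that zeros $y_i\in\Omega$ of $w$ tend to the projection of $x_0$. Rescale
about the nearest boundary points by the factor $d(y_i)$, and divide $w$ by
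$d(y_i)^2$. The limit $w_\infty$ is defined on a half-space, has an interior
zero, and satisfies $0\le w_\infty\le cd^2$ and
$a_{ij}D_{ij}w_\infty=\text{const}>0$ with constant $a_{ij}$. For a suitable
$c_0>0$, the function $w_\infty-c_0d^2$ solves the homogeneous equation and has
zero Cauchy data. So $w_\infty=c_0d^2$, which has no interior zero.

Hence $w>0$ in $\Omega$ near $x_0$. Each ordered graph of the group then equals
$u^+$ or $u^-$ throughout, and $x_0$ is a strict classical singularity.
\end{proof}

\appendix
\section{On the hypotheses (\textbf T$_0$) and (a2)}\label{app}

Let $T\subset[0,1]$ be a compact set containing $0$ and $1$. Choose
$G\in C^\infty(\R)$ with $|G|<\frac14$, vanishing outside $[0,1]$ and to infinite
order on $T$. On each component of $[0,1]\setminus T$, let $G$ be odd about the
midpoint and positive on the left half. Put
\[
S(t)=\tfrac12|T\cap(-\infty,t]|,\qquad
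u_\pm(t)=\int_0^t\tan\arcsin(S\pm G),\qquad g(x)=G'(x_1).
\]
On each component of $[0,1]\setminus T$, $S$ is constant and $G$ is odd. Hence
$u_+>u_-$ on these components and $u_+=u_-$ elsewhere. Regard $u_\pm$ as
functions of $x_1$ on $\R^n$. Their graphs have mean curvature $S'\pm g$.

Let $V_0=|\graph u_+|+|\graph u_-|$. Its mean curvature is bounded, and its
coincidence set lies in $\{g=0\}$. Away from $T$ its sheets are $J_g$-stationary,
with the upward and the downward normal respectively. They are stable, because
they are graphs and $g$ does not depend on $x_{n+1}$.

\emph{(\textbf T$_0$) cannot be omitted.} Let $T$ be a Cantor set in which every
non-empty relatively open subset has positive measure. Then $V_0$ satisfies every
hypothesis of \cite[Theorem 1.3]{BW19}, and every hypothesis of Theorem
\ref{thm:pmc} except (\textbf T$_0$). The curvature equals $\frac12$ almost
everywhere over $T$, and tends to $0$ as $T$ is approached from outside. So no
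point over $T$ belongs to $\text{gen-reg}\,V_0$, and these points have positive
$\Hc^n$ measure. Theorem \ref{thm:reg} does apply here, and all points are
sheeted.

\emph{Non-strict classical singularities must be excluded.} Let
$T=\{0\}\cup\{1/i:i\ge1\}$, so that $S=0$, and let $V=V_0+|\{x_1=0\}|$. This is a
smooth, oriented, stable, $J_g$-stationary immersion. It satisfies (\textbf T),
(\textbf T$_0$), (b), (b$^T$) and (b$^*$). Its sheets cross along
$\Gamma=\{x_1=x_{n+1}=0\}$, which has dimension $n-1$. The touching sets at
$x_1=1/i$ accumulate at every point of $\Gamma$. So near no point of $\Gamma$ is
$M$ a union of hypersurfaces that meet only along a common boundary. Thus $V$ has
no classical singularities in the sense of \cite{BW19}.

\end{document}
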